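# Uniqueness for an Inverse Parabolic Problem with a Single Source

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Coefficient Inverse Problem for the equation $u_t=\Delta u-c(x)u$ in three dimensions is considered. The data come from one instantaneous source and are recorded on the boundary of a convex body during an arbitrarily short time. We prove that, for a generic smooth body, these data determine every smooth coefficient that is known near the source. The generic set does not depend on the coefficient. The same holds in the whole space, and in fixed angle inverse scattering, for coefficients that jump or vanish to a finite order at the boundary of the body. The key element is a theorem about billiards: generically, the reflected rays of one source do not stay in any smooth hypersurface of the space of lines.

## 1. Introduction

In this paper, we prove uniqueness theorems for a 3D Coefficient Inverse Problem (CIP) for a parabolic PDE with a single source. This CIP arises in heat conduction and in optical imaging with diffuse light, where $c$ is the absorption coefficient. The data are non redundant: like $c$, they depend on three variables.

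Our starting point is the work of Klibanov, Li and Zhang [12], who constructed a globally convergent numerical method for a CIP for this equation. Besides boundary data, their method needs a positive snapshot $u(x,t_0)$ throughout the domain. So does the Bukhgeim–Klibanov method [3], on which it rests; see also [7]. The snapshot can be moved to the initial time under additional conditions [8], but it must still be nonzero wherever $c$ is sought. In imaging, the interior is inaccessible and the source is localized. This leads to the question: *Do the boundary data of one localized source determine the coefficient?*

The Laplace transform turns this into the long standing question about one point source, or one plane wave, for the wave equation with a potential. Uniqueness is known for small potentials [1] and for generic potentials [20]. Singularities of the potential can be recovered [4, 19]. Rakesh and Salo [15, 16] proved uniqueness for two opposite plane waves, and for one wave when the potential is symmetric or horizontally controlled. A general claim appears in [18], but later work treats the problem as open [13]. For one point source, Klibanov, Li and Niu [11] obtained Lipschitz stability after replacing $t$-derivatives with finite differences of a fixed step.

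We answer the question for the exact equation, when the body is generic and its boundary reflects waves. Reflection may come from a boundary condition or from the edge of the coefficient itself. No smallness, symmetry, analyticity or genericity is required of the coefficient. This distinguishes our results from [20]. It also distinguishes them from arguments based on simple eigenvalues, which are generic for each fixed $c$ [21], but with an exceptional set that moves with $c$.

Heat data on a short time interval contain the wave data for all times. Hence they give the integrals of the difference of two coefficients along multiply reflected rays. Some of these rays come back arbitrarily close to the direct rays. If they come back from enough directions, then the X-ray transform of the difference vanishes to infinite order on the direct rays, and this forces the difference to vanish.

The main difficulty is that the direct rays have codimension two, so Poincaré recurrence is not enough. A $C^\infty$ closing lemma would help, but we know of none for billiards in three dimensions. Instead, we show that a persistent failure produces smooth invariant curves. The boundary can then be bent without moving the trajectories on these curves, and this gives a contradiction.

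Several tools are borrowed. Changing curvature along a fixed trajectory is a standard device [2, 14]; here it is applied to an infinite trajectory and combined with Sturm monotonicity. We also use Denjoy's theorem [5], Gaussian beams [9, 17], and the unique continuation of Ilmavirta and Mönkkönen [6].

In section 2 we state the inverse problems. Section 3 describes reflected rays. In section 4 we formulate our theorems, which are proved in sections 5–7.

## 2. Statement of the Coefficient Inverse Problems

A *body* is a bounded convex domain $\Omega\subset\mathbb R^3$ with a $C^\infty$ boundary of positive Gauss curvature. Through their support functions, bodies form an open subset $\mathcal Q$ of $C^\infty(S^2)$. A set is *residual* if its complement is a countable union of nowhere dense sets. A function is *flat* at a point if it vanishes there with all derivatives.

A *source* $s$ is either a point $x_0\notin\partial\Omega$ or a direction $\omega\in S^2$. For a point, let $\mu=\delta_{x_0}$. For a direction, let $\mu$ be the area measure of a plane $\{x\cdot\omega=\text{const}\}$, where $x\cdot\omega>\text{const}$ on $\overline\Omega$. Below $c\in C^\infty(\overline\Omega)$ is real valued and $0\le T_1<T_2$.

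**Coefficient Inverse Problem 1 (CIP1).** *Let $s=x_0\in\Omega$ and*
$$u_t=\Delta u-cu\ \text{ in }\Omega\times(0,\infty),\qquad u|_{t=0}=\mu, \tag{2.1}$$
*with the zero Dirichlet or the zero Neumann boundary condition. Given the other Cauchy datum of $u$ on $\partial\Omega\times(T_1,T_2)$, find $c$.*

**Coefficient Inverse Problem 2 (CIP2).** *Let $s$ be a direction or a point outside $\overline\Omega$. Extend $c$ by zero, and let*
$$u_t=\Delta u-cu\ \text{ in }\mathbb R^3\times(0,\infty),\qquad u|_{t=0}=\mu. \tag{2.2}$$
*Given $u$ on $\partial\Omega\times(T_1,T_2)$, find $c$.*

We say that $c$ has an *edge of finite order* if, for some integer $p\ge0$,
$$c=\operatorname{dist}(x,\partial\Omega)^p\,c^\flat\ \text{ in }\Omega\text{ near }\partial\Omega, \tag{2.3}$$
where $c^\flat$ is smooth up to $\partial\Omega$ and has no zeros on $\partial\Omega$. Every $c$ that is positive on $\overline\Omega$ satisfies (2.3) with $p=0$.

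## 3. Reflected Rays

### 3.1. The billiard map

Let $\mathcal L$ be the four-dimensional manifold of oriented lines, and let $\mathcal B\subset\mathcal L$ be the open set of lines meeting $\Omega$. Denote by $y(\ell)$ the point where $\ell\in\mathcal B$ enters $\Omega$. Reflection at the exit point defines the billiard map $\sigma:\mathcal B\to\mathcal B$. It is a diffeomorphism preserving a finite smooth measure.

The set $L_s\subset\mathcal B$ of *direct rays* consists of the lines with direction $\omega$, or of the lines that pass through $x_0$ before their exit point. Put
$$Z_s=\bigcup_{m\ge0}\sigma^mL_s .$$

**Definition.** *The pair $(\Omega,s)$ is **spreading** if there is no $\ell\in L_s$ with a $C^\infty$ function $G$, defined near $\ell$, such that $dG(\ell)\ne0$ and $G=0$ on $Z_s$.*

### 3.2. Jacobi fields

We recall the linearization of $\sigma$; see [14]. Let $\ell_i=\sigma^i\ell$ and $y_i=y(\ell_i)$ for $i\in\mathbb Z$. Let $r$ be arc length along this trajectory, with $r=r_i$ at $y_i$. Identify the planes normal to the lines $\ell_i$ with $\mathbb R^2$ by the reflections.

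A tangent vector to $\mathcal L$ at $\ell_i$ is an affine function of $r$ with values in $\mathbb R^2$. A *Jacobi field* is a continuous function $J(r)$, affine on each $[r_i,r_{i+1}]$, such that
$$J'(r_i+)-J'(r_i-)=-K_iJ(r_i),\qquad K_i\xi\cdot\xi=2\cos\vartheta_i\ \mathrm{II}(P_i\xi,P_i\xi). \tag{3.1}$$
Here $K_i$ is symmetric, $\vartheta_i$ is the angle of incidence, $\mathrm{II}$ is the second fundamental form, and $P_i$ projects along $\ell_i$ onto $T_{y_i}\partial\Omega$.

The map $D\sigma^m$ sends the piece of $J$ on $\ell_0$ to its piece on $\ell_m$. The Wronskian $\{J,\tilde J\}=J\cdot\tilde J'-J'\cdot\tilde J$ is constant and is a symplectic form.

For $\ell\in L_s$, let $R_sJ$ be the value of the affine function $J$ at $x_0$ if $s=x_0$, and let $R_sJ=J'$ if $s=\omega$. Then $V_s=\ker R_s$ is the tangent plane of $L_s$, and it is Lagrangian.

Let $h\in C^\infty(\partial\Omega)$. For small $t$, *bending by $h$* means moving the boundary inward by $th$. Denote the new body by $\Omega_t$ and its billiard map by $\sigma_t$. If $h=dh=0$ at the reflection points of a trajectory, then this trajectory does not change, while $K_i$ becomes
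$$K_i+2t\cos\vartheta_i\ \operatorname{Hess}h(P_i\,\cdot,P_i\,\cdot). \tag{3.2}$$

## 4. Theorems

**Theorem 1** (spreading is generic). *Spreading pairs form a residual subset of the space of all pairs $(\Omega,s)$. Moreover, for every fixed source $s$, the pair $(\Omega,s)$ is spreading for a residual set of $\Omega\in\mathcal Q$.*

**Theorem 2** (uniqueness for CIP1). *Let $x_0\in\Omega$ and let $(\Omega,x_0)$ be spreading. If $c_1,c_2\in C^\infty(\overline\Omega)$ coincide near $x_0$ and produce the same data of CIP1, then $c_1=c_2$.*

**Theorem 3** (uniqueness for CIP2). *Let $s$ be a direction or a point outside $\overline\Omega$, and let $(\Omega,s)$ be spreading. Let $c_1,c_2\in C^\infty(\overline\Omega)$, and let $c_1$ have an edge of finite order. If $c_1$ and $c_2$ produce the same data of CIP2, then $c_1=c_2$.*

**Theorem 4** (fixed angle scattering). *Let $(\Omega,\omega)$ be spreading, and let $c_1,c_2$ be as in Theorem 3, extended by zero. Suppose that the scattering amplitudes of $-\Delta+c_1$ and $-\Delta+c_2$ for the single incident direction $\omega$ coincide for all outgoing directions and all frequencies in an interval. Then $c_1=c_2$.*

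**Remarks.**

1. Spreading is a purely geometric property. Thus one residual set of bodies serves all coefficients at once.
2. In Theorem 3 it suffices to observe $u$ on any open set outside $\overline\Omega$, since solutions of the heat equation are analytic in $x$. If $c_1=c_2$ near $\partial\Omega$ in Theorem 2, then any open part of $\partial\Omega$ suffices, by parabolic unique continuation.
3. Our theorems do not cover every body. For example, a ball is not spreading. They do not cover potentials in $C_0^\infty(\mathbb R^3)$, which have no edge. We prove no stability estimate.

## 5. Proof of Theorem 1

**Lemma 1.** *Let a smooth function vanish on a subset $E$ of a manifold, and suppose it is not flat at some point of $E$. Then, near some $e\in E$, there is a smooth function $G$ with $G=0$ on $E$ and $dG(e)\neq0$.*

*Proof.* Let $j\ge1$ be the least order of vanishing at the points of $E$, attained at $e$. Take for $G$ a suitable partial derivative of order $j-1$. $\square$

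**Lemma 2.** *For a residual set of pairs $(\Omega,\ell)$ with $\ell\in\mathcal B$, the following holds. On every two-dimensional space of Jacobi fields along the trajectory of $\ell$, each of the maps*
$$J\mapsto J(r_i),\qquad J\mapsto J'(r_i+)$$
*is bijective for all but at most four $i\in\mathbb Z$.*

*Proof.* Fix one of the two maps and indices $i_1<\dots<i_5$. The set of $(\Omega,\ell)$ for which some plane fails at all five indices is closed. We show that it has no interior.

Put $k_j=i_j-1$ for the first map and $k_j=i_j$ for the second. By (3.1), on a given plane the map with index $i_j$ is a nonzero multiple of $A'-K_{k_j}A$. Here the $2\times2$ matrices $A,A'$ are determined by the Cauchy data at $r_{k_j}-$, and $\ker A\cap\ker A'=0$. Such a matrix is invertible for a generic complex symmetric $K_{k_j}$. This is clear if $A$ has rank $0$ or $2$. If the rank is $1$, then $A'$ is nonzero on $\ker A$, and the image of a vector outside $\ker A$ can be chosen freely.

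Let $\mathcal S_0$ be the four-dimensional Grassmannian of complex planes of Cauchy data at $r_{k_1}-$. Let $\mathcal S_j$ consist of the planes that fail at $i_1,\dots,i_j$. The set $\mathcal S_{j-1}$ does not depend on $K_{k_j}$. Choose complex matrices $K_{k_1},\dots,K_{k_5}$ in turn, so that $\mathcal S_j$ misses a point of each irreducible component of $\mathcal S_{j-1}$. The dimension drops each time, so $\mathcal S_5=\emptyset$.

Since $\mathcal S_0$ is projective, the tuples $(K_{k_j})$ with $\mathcal S_5\neq\emptyset$ form an algebraic set. We have shown that it is proper, so its real points are nowhere dense.

If the finitely many reflection points involved are distinct, then (3.2) lets us vary the $K_{k_j}$ independently. This is the case for a dense set of $(\Omega,\ell)$. Indeed, real analytic bodies are dense in $\mathcal Q$. For them, $y_i$ and $y_{i'}$ are analytic on the connected set $\mathcal B$. They differ for nearly tangent $\ell$, since the chords between them are then nearly parallel. $\square$

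We prove Theorem 1 by contradiction. We use two facts from [10, Theorems 8.41 and 21.6]. The first is the Kuratowski–Ulam theorem: a residual subset of a product of Polish spaces has residual sections over a residual set. The second is that a projection of a Borel set has the Baire property.

**Step 1. A persistent hypersurface.** Let $B$ run over a countable base of coordinate balls of $\mathcal L$, and let $M\in\mathbb N$. Let $F(B,M)$ be the set of pairs such that $\overline B\subset\mathcal B$, $L_s\cap B\ne\emptyset$, and some $G\in C^\infty(B)$ satisfies
$$G=0\text{ on }Z_s\cap B,\qquad 1\le|\nabla G|\le M,\qquad \operatorname{Lip}(\nabla G)\le M. \tag{5.1}$$
These sets cover the pairs that are not spreading, and they are projections of Borel sets.

If spreading pairs are not residual, then some $F(B,M)$ is residual in a nonempty open set $\mathcal U\times X$. We may assume that $\overline B\subset\mathcal B$ and $L_s\cap B\neq\emptyset$ throughout this set. Each point of $Z_s$ can be continued continuously in $(\Omega,s)$. Hence, by the Arzelà–Ascoli theorem,
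$$\text{for every }(\Omega,s)\in\mathcal U\times X\text{ some }G\in C^{1,1}(B)\text{ satisfies (5.1).} \tag{5.2}$$

Fix $\Omega\in\mathcal U$ such that Lemma 2 holds for a residual set of $\ell$, and such that $X'=\{s\in X:(\Omega,s)\in F(B,M)\}$ is residual in $X$. Consider the nonempty open set
$$B_0=B\cap\bigcup_{s\in X}L_s.$$
Call $\ell\in B_0$ *typical* if its direction is in $X'$ or, for point sources, if $\ell\in L_s$ for infinitely many $s\in X'$. Typical lines are residual in $B_0$, by the Kuratowski–Ulam theorem applied to $\{(\ell,s):\ell\in L_s\}$.

Let $E$ be the set of $\ell\in B_0$ that are recurrent, satisfy Lemma 2, and have only typical iterates in $B_0$. By Poincaré recurrence, $E$ is residual in $B_0$.

**Step 2. There are no periodic lines in $B_0$.** Suppose that $\sigma^m\ell=\ell\in L_s\cap B$ with $m\ge1$ and $s\in X$. Bend by a function with nondegenerate zero minima at the reflection points. Then $K_i$ becomes $K_i+tA_i$ with $A_i>0$.

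By (3.1), the map $R_sD\sigma_t^m|_{V_s}$ is a polynomial in $t$. Its leading coefficient is a nonzero multiple of $A_m\cdots A_1$; for a point source this uses $x_0\notin\partial\Omega$. So this map is invertible for some small $t$. Then $L_s$ and $\sigma_t^mL_s$ are transversal at $\ell$. But both lie in the hypersurface $\{G=0\}$ given by (5.2), which is impossible.

**Step 3. Orbits lie on curves.** Let $\ell\in E$, and let $\mathcal C$ be the closure in $\mathcal B$ of its forward orbit. Since $\ell$ is recurrent and not periodic, $\sigma\mathcal C=\mathcal C$ and $\mathcal C$ has no isolated points.

At each $\ell_m$, take the common kernel of the differentials of all smooth functions vanishing on $\mathcal C$ near $\ell_m$. These kernels correspond under $D\sigma$, so they form one space $T$ of Jacobi fields.

Suppose that $T$ contains a plane $T'$. Let $\ell_m\in B\cap L_s$ with $s\in X'$. Then $\mathcal C\subset\overline{Z_s}$, so (5.1) gives $T'+V_s\subset\ker dG(\ell_m)$. Thus $R_s$ is singular on $T'$.

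For a direction, this says that $J\mapsto J'(r_m+)$ is singular on $T'$. For point sources, the determinant of $J\mapsto J(r)$ is a polynomial on the line $\ell_m$ with infinitely many zeros. So it also vanishes at $r_m$. This happens at infinitely many returns to $B_0$, contrary to Lemma 2.

Hence $\dim T\le1$. Three smooth functions with independent differentials therefore vanish on $\mathcal C$ near $\ell$. Thus, *near $\ell$, the set $\mathcal C$ lies on a smooth arc.*

**Step 4. Some $\mathcal C$ is a compact smooth curve on which all orbits are dense.** By Step 3, for each $\ell\in E$ there are a rational linear form $\alpha$ in the coordinates of $B$ and an integer $j$ such that
$$|\sigma^m\ell-\ell|\le|\alpha(\sigma^m\ell-\ell)|\quad\text{whenever }m\ge0,\ \sigma^m\ell\in B,\ |\sigma^m\ell-\ell|<1/j .$$
For fixed $\alpha$ and $j$, this is a closed condition on $\ell\in B_0$. By Baire's theorem it holds on a ball $B_1\subset B_0$ of diameter less than $1/j$. With Step 2, we obtain for **every** line $q$
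$$0<|\sigma^iq-\sigma^{i'}q|\le|\alpha(\sigma^iq)-\alpha(\sigma^{i'}q)|\quad\text{if } i\ne i',\ \ \sigma^iq,\sigma^{i'}q\in B_1. \tag{5.3}$$

Fix $\ell\in E\cap B_1$ and its set $\mathcal C$. By (5.3), $\alpha$ is a coordinate on the arc of Step 3. Points with a dense forward orbit are residual in $\mathcal C$. All but countably many points of $\mathcal C$ on the arc are accumulation points of $\mathcal C$ from both sides. Choose $p\in\mathcal C$ near $\ell$ with both properties.

Shrink $B_1$ to a ball about $p$, of radius $3\rho$, in which $\mathcal C$ lies on the arc. Write $p_j=\sigma^jp$ and $\alpha_j=\alpha(p_j)$, and shift $\alpha$ so that $\alpha_0=0$.

Choose $i_\pm\ge1$ and a ball $B'\ni p$ of diameter less than $\rho$ such that, for all $q\in B'$,
$$\sigma^{i_\pm}q\in B_1,\qquad \alpha(\sigma^{i_-}q)<\alpha(q)<\alpha(\sigma^{i_+}q)<\alpha(\sigma^{i_-}q)+\rho .$$
Call $j\ge0$ *trapped at $q$* if $\sigma^jq\in B_1$ and $\alpha(\sigma^{i_-}q)<\alpha(\sigma^jq)<\alpha(\sigma^{i_+}q)$. In that case $|\sigma^jq-q|<\rho$ by (5.3). So $\sigma^jq$ stays away from $\partial B_1$ as $q$ varies, and (5.3) forbids equality in the two inequalities. Hence the set of $q$ at which $j$ is trapped is open and closed in $B'$. By (5.3) again,
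$$\text{the trapped indices, ordered by }\alpha(\sigma^jq),\text{ do not depend on }q\in B'. \tag{5.4}$$

Choose trapped indices $a,b$ with $p_a,p_b\in B'$ and $\alpha_b<0<\alpha_a$. Let
$$I=\{j\ge0:\ p_j\in B_1,\ \alpha_b\le\alpha_j\le\alpha_a\}.$$
All indices in $I$ are trapped. Apply (5.4) at $q=p$, $q=p_a$ and $q=p_b$. This gives $\alpha_b<\alpha_{a+b}<\alpha_a$. It also shows that the following maps send indices of $I$ to $I$ and are increasing:
$$\alpha_j\mapsto\alpha_{j+a}\ \text{ from }[\alpha_b,0]\text{ to }[\alpha_{a+b},\alpha_a],\qquad \alpha_j\mapsto\alpha_{j+b}\ \text{ from }[0,\alpha_a]\text{ to }[\alpha_b,\alpha_{a+b}]. \tag{5.5}$$
So $I$ has bounded gaps. Let $\mathcal C_0$ be the closure of $\{p_j:j\in I\}$. Then $\mathcal C$ is a finite union of images $\sigma^i\mathcal C_0$, and hence it is compact.

Let $S=\alpha(\mathcal C_0)$. The maps (5.5) are restrictions of smooth functions, obtained by applying $\alpha\circ\sigma^a$ and $\alpha\circ\sigma^b$ to the arc. Since $\mathcal C$ has no isolated points, $D\sigma^a$ and $D\sigma^b$ preserve the tangent lines of the arc at the relevant points of $\mathcal C_0$. The points $p,p_a,p_b$ are accumulation points from both sides. Therefore these smooth functions have positive derivatives on their respective parts of $S$.

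After changing them on finitely many gaps of $S$, we get two smooth diffeomorphisms between the intervals in (5.5). Together they define an orientation preserving homeomorphism of the circle $[\alpha_b,\alpha_a]/(\alpha_b\sim\alpha_a)$. It maps the closed set $S$ into itself. By Step 2 it has no periodic point in $S$, so its rotation number is irrational.

The logarithm of its derivative has bounded variation. Thus all its orbits are dense, by Denjoy's theorem [5, Chapter VI]. Hence $\mathcal C_0$ is an arc with $p$ in its interior, and every forward orbit in $\mathcal C$ is dense in $\mathcal C$. It follows that $\mathcal C$ is a compact one-dimensional submanifold. Backward orbits are then dense in $\mathcal C$ as well.

**Step 5. Bending along the curve.** Let $\Theta\neq0$ be a Jacobi field along the trajectory of $\ell$ that is tangent to $\mathcal C$. By Lemma 2, both $\Theta(r_i)$ and $\Theta'(r_i+)$ are nonzero for all but finitely many $i$. After replacing $\ell$ by one of its returns to $B_0$, we can choose $s\in X$ with $\ell\in L_s$ and $R_s\Theta\ne0$.

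The set $y(\mathcal C)\subset\partial\Omega$ has positive length, while the critical values of $y|_{\mathcal C}$ have zero length. Near a noncritical value, $y(\mathcal C)$ is a finite union of smooth arcs. Apply Lemma 1 to the product of their defining functions, and multiply by a cutoff. We obtain $v\in C^\infty(\partial\Omega)$ that vanishes on $y(\mathcal C)$ and has $dv\ne0$ at some point of $y(\mathcal C)$.

Bend by $h=v^2$. For a small $t_0>0$ and $0\le t\le t_0$, we have $\Omega_t\in\mathcal U$ and $\sigma_t=\sigma$ on $\mathcal C$. By (3.2), $K_i$ becomes $K_i+t\,w_i\otimes w_i$, where
$$w_i\cdot\xi=2\sqrt{\cos\vartheta_i}\;dv(P_i\xi),\qquad w_i\cdot\Theta(r_i)=0 .$$
In particular, $\Theta$ is a Jacobi field for every $t$.

Let $H=\mathbb R\Theta+V_s$, a hyperplane in $T_\ell\mathcal L$. Its symplectic complement is spanned by some $J\in V_s$. We have $\{J,\Theta\}=0$, and $J,\Theta$ are independent. Continue $J$ to a Jacobi field $J^t$ for $\Omega_t$.

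The backward orbit of $\ell$ is dense in $\mathcal C$, so $w_{-k}\ne0$ for infinitely many $k\ge0$. By Lemma 2, for one such $k$ the vectors $J^0(r_{-k})$ and $\Theta(r_{-k})$ are independent. Then
$$w_{-k}\cdot J^0(r_{-k})\ne0. \tag{5.6}$$

Let $G_t$ be given by (5.2) for $(\Omega_t,s)$. It vanishes on $\mathcal C\cap B$ and on each $\sigma_t^mL_s\cap B$. Therefore
$$\ker dG_t(\ell_m)=D\sigma_t^mH\quad\text{whenever }m\ge0,\ \ell_m\in B.$$
Take a return $m>k$ with $\delta=|\ell_m-\ell|$ small. By (5.1), $D\sigma^m_tH$ is within $O(\delta)$ of $H$. Hence the line spanned by $j(t)=D\sigma_t^mJ$ is within $O(\delta)$ of $\mathbb RJ$. These estimates are uniform in $t$ and $m$.

Along $\mathcal C$ near $\ell$, choose smooth vector fields $J_1,J_2$ that are symplectically orthogonal to $\mathcal C$, with $\{J_1,J_2\}=1$ and $J_1(\ell)=J$. At $\ell_m$ we can write $j=\xi J_1+\eta J_2$ modulo $\Theta$. Then $|\xi|$ is comparable to $|j|$, and
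$$|\eta(t)/\xi(t)|\le C\delta\quad\text{for }0\le t\le t_0. \tag{5.7}$$

The Wronskian $\{J^t,\partial_tJ^t\}$ vanishes on $\ell_0$. By (3.1), it jumps by $-(w_i\cdot J^t(r_i))^2$ at $r_i$. Hence
$$-\xi^2\,\frac{d}{dt}\frac{\eta}{\xi}=\sum_{i=1}^m\big(w_i\cdot J^t(r_i)\big)^2\ \ge\ \big(w_{m-k}\cdot J^t(r_{m-k})\big)^2. \tag{5.8}$$

The number $|w_{m-k}\cdot J^t(r_{m-k})|/|j|$ is computed by continuing $j/|j|$ backward through the fixed number $k$ of reflections. So it is a continuous function of $(\ell_m,j/|j|,t)$. By (5.6), it is positive at $(\ell,\pm J/|J|,0)$.

Decrease $t_0$ if necessary. For all sufficiently close returns, (5.8) gives $-\frac{d}{dt}(\eta/\xi)\ge\kappa>0$ on $[0,t_0]$, with $\kappa$ independent of $m$. Then $\kappa t_0\le2C\delta$ by (5.7). This is false for small $\delta$.

Thus spreading pairs are residual. By the Kuratowski–Ulam theorem, the second assertion holds for some point and for some direction. Since spreading is invariant under Euclidean motions, it holds for all of them. $\square$

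## 6. Proof of Theorem 2

Sections 6.1–6.3 apply to both CIPs. Put $f=c_1-c_2$, $\tau(x)=\operatorname{dist}(x,\operatorname{supp}\mu)$, $\Box=\partial_t^2-\Delta$ and $\Sigma=\partial\Omega\times\mathbb R$.

### 6.1. Line integrals

Let $\mathcal Xf(\ell)$ be the integral of $f$ over $\ell\cap\Omega$. This function is smooth on $\mathcal B$. For an exterior source, let $\Gamma=y(L_s)$ be the illuminated part of $\partial\Omega$. It is an open set.

**Lemma 3.** *Let $(\Omega,s)$ be spreading. Let $\mathcal Xf=0$ on $Z_s\cap O$, where $O\subset\mathcal B$ is an open set containing $L_s$. Assume that either*

*(i) $s=x_0\in\Omega$ and $f=0$ near $x_0$, or*

*(ii) $s$ is a direction or an exterior point, and $f$ is flat on $\Gamma$.*

*Then $f=0$.*

*Proof.* First, $\mathcal Xf$ is flat on $L_s$. Otherwise Lemma 1 gives a function $G$ near some $\sigma^m\ell$ with $\ell\in L_s$. Since $\sigma Z_s\subset Z_s$, the function $G\circ\sigma^m$ would contradict spreading. Below, $f$ is extended by zero.

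(i) We follow [6]. Let $x_0=0$. The function
$$\int f(x')|x-x'|^{-2}dx'$$
is a constant multiple of the mean of $\mathcal Xf$ over the lines through $x$. So it is flat at $0$, and $f$ is orthogonal to all derivatives of $|x|^{-2}$.

Let $P$ be a homogeneous harmonic polynomial of degree $d$. Then
$$P(\partial)|x|^{-2}=(-2)^dd!\,P|x|^{-2-2d},\qquad \Delta(P|x|^a)=a(a+2d+1)P|x|^{a-2}.$$
Hence $f$ is orthogonal to $P|x|^{-2-2d-2j}$ for all $j\ge0$. The support of $f$ is a compact subset of $\mathbb R^3\setminus\{0\}$. By the Weierstrass theorem, all its spherical harmonic coefficients vanish.

(ii) Choose coordinates so that $\omega=(0,0,1)$, or so that $x_0=0$ and $\overline\Omega\subset\{x_3>0\}$. For $a,v\in\mathbb R^2$ put
$$g(a,v)=\int f(a+zv,z)\,dz.$$
The direct rays are $\{v=0,\ a\in D\}$, respectively $\{a=0,\ v\in D\}$, where $D$ is a bounded convex domain. In these two cases set
$$M_j(a)=\int z^jf(a,z)\,dz,\qquad M_j(v)=\int z^{-j}f(zv,z)\,dz .$$
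In the sense of distributions, $\partial_v^\gamma g|_{v=0}=\partial_a^\gamma M_{|\gamma|}$, respectively $\partial_a^\gamma g|_{a=0}=\partial_v^\gamma M_{|\gamma|}$. Since $g$ is flat on $L_s$, each $M_j$ is a polynomial on $D$.

A direct chord starts on $\Gamma$, where $f$ is flat, and its length is $O(\operatorname{dist}(\cdot,\partial D)^{1/2})$. So $M_j$ vanishes to infinite order at $\partial D$. Hence $M_j=0$ for all $j$, and $f=0$ by the Weierstrass theorem. $\square$

### 6.2. An integral identity

Let $u_j$ correspond to $c_j$. For $t>0$, the difference $u_1-u_2$ is analytic in $t$ with values in $H^2$. It tends to zero in $L_2$ as $t\to0$. So equality of the data extends to all $t>0$.

In CIP2, the energy identity for the exterior Dirichlet problem then gives $u_1=u_2$ outside $\Omega$. Thus, in both problems, $u_1-u_2$ has zero Cauchy data on $\partial\Omega$.

For large $\beta$ let
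$$g_j=\int_0^\infty e^{-\beta^2t}u_j\,dt=(\beta^2-\Delta+c_j)^{-1}\mu.$$
Green's formula gives
$$\int_\Omega\big[(g_1-g_2)(\beta^2-\Delta+c_2)V_0+fg_1V_0\big]dx=0\quad\text{for all }V_0\in C^\infty(\overline\Omega). \tag{6.1}$$
From now on we use only (6.1).

Take $\chi\in C_0^\infty(-\varepsilon,\varepsilon)$ with $\chi(0)=1$, and let $\lambda\to\infty$. Let $U_j$ solve
$$(\Box+c_j)U_j=\chi(t)e^{-i\lambda t}\mu,\qquad U_j=0\text{ for }t<-\varepsilon,$$
with the boundary condition in the case of CIP1. Then $U_j=0$ for $t<\tau(x)-\varepsilon$. The local $L_2$ norms of $U_j$ grow at most polynomially in $\lambda$.

The Laplace transform of $U_j$ is that of $\chi e^{-i\lambda t}$ multiplied by $g_j$. Inverting it in (6.1), we obtain
$$\iint_{\Omega\times\mathbb R} fU_1V\,dx\,dt=-\iint_{\Omega\times\mathbb R}(U_1-U_2)(\Box+c_2)V\,dx\,dt \tag{6.2}$$
for every $V\in C_0^\infty(\overline\Omega\times\mathbb R)$.

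Write $\approx$ for equality up to $O(\lambda^{-\infty})$. Let $Y$ be a compactly supported, piecewise smooth $C^1$ function that is smooth near the source. In CIP1, let it satisfy the boundary condition. Suppose that
$$(\Box+c_2)V\approx0\ \text{ in }\Omega\times\mathbb R,\qquad(\Box+c_1)Y\approx1_\Omega fV\ \text{ for }t\ge\tau(x)-\varepsilon. \tag{6.3}$$
Testing the equation for $U_1$ with $Y$ and using (6.2), we obtain
$$\mathcal M(Y):=\iint\chi(t)e^{-i\lambda t}\,Y\,d\mu\,dt=O(\lambda^{-\infty}). \tag{6.4}$$
It suffices that the boundary or $C^1$ matching conditions hold up to $O(\lambda^{-\infty})$ with all derivatives. Such errors can be removed by adding a function of the same size.

### 6.3. Gaussian beams

We recall the following facts [9, 17]. A *beam* along a ray $t\mapsto(x_*+t\theta,t)$, $|\theta|=1$, is a function $e^{i\lambda\varphi}a$, where $a\sim\sum\lambda^{-j}a_j$ is supported in a thin tube about the ray. On the ray, $\varphi=0$, $d\varphi=dt-\theta\cdot dx$, and $\varphi_t^2-|\nabla\varphi|^2$ is flat. The function $\operatorname{Im}\varphi$ is comparable to the squared distance from the ray.

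Let $q$ be smooth and $g\sim\sum\lambda^{-j}g_j$. Then $(\Box+q)(e^{i\lambda\varphi}a)\approx e^{i\lambda\varphi}g$ if, to infinite order on the ray,
$$i\mathcal Ta_{j+1}+(\Box+q)a_j=g_j,\qquad\mathcal T=2\varphi_t\partial_t-2\nabla\varphi\cdot\nabla+\Box\varphi. \tag{6.5}$$
On the ray, $\mathcal T=2\,d/dt+\Box\varphi$. The Taylor series of the $a_j$ can be prescribed freely on a transversal hypersurface, and they are then determined along the whole ray. If $g=0$ and the leading amplitude is nonzero at one point of the ray, it is nonzero at all of them.

Where the ray crosses $\Sigma$ transversally, there is a *mirror phase* $\psi$. It equals $\varphi$ on $\Sigma$, has the opposite normal derivative there, and belongs to the mirror image of the ray.

We need two consequences.

**(A)** Let $V=e^{i\lambda\varphi}a$ solve $(\Box+c_2)V\approx0$, with $a_0\ne0$ on the ray. Let $(\Box+c_1)(e^{i\lambda\varphi}b)\approx fV$, where $b=\lambda^{-1}b_1+\cdots$ and $b_1=0$ on the ray at time $t''$. By (6.5), on the ray,
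$$b_1(t')=\frac i2\,a_0(t')\int_{t'}^{t''}f\,dt .$$

**(B)** Suppose that a ray meets $\operatorname{supp}\mu$ at $t=0$, orthogonally if $\operatorname{supp}\mu$ is a plane. Let a beam along it have leading term $\lambda^{-N}b_N$, with $b_N\ne0$ there. On $\operatorname{supp}\mu\times\mathbb R$, the phase $\varphi-t$ has a critical point whose Hessian has a positive definite imaginary part. Rescaling by $\lambda^{-1/2}$ shows that $|\mathcal M|$ of this beam is comparable to $\lambda^{-N-1/2}$ for a point and to $\lambda^{-N-3/2}$ for a plane. For a beam along any other ray, $\mathcal M=O(\lambda^{-\infty})$ if $\varepsilon$ is small. Indeed, wherever the phase is real, it is then nonstationary.

### 6.4. End of the proof

Consider a billiard trajectory that leaves $x_0$ at time $t_0=0$ and is reflected at times $t_1<t_2<\cdots$. Fix $m\ge0$. We claim that the integral of $f$ over the segment $[t_m,t_{m+1}]$ vanishes.

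Let $V=e^{i\lambda\varphi}a$ be a beam for $c_2$ along the line of this segment, with $a_0\neq0$, cut off outside $\overline\Omega$. We build $Y$ backward in time.

On this segment, take $e^{i\lambda\varphi}b$ as in (A). Choose the values of $b$ on $\Sigma$ near $t_{m+1}$ so that the boundary condition holds. This means $b=0$, or $i\lambda\varphi_\nu b+\partial_\nu b=0$. In both cases $b_1=0$ there.

At each of the times $t_m,\dots,t_1$, add a beam for $c_1$ along the preceding segment, with the mirror phase. The boundary condition determines its amplitude on $\Sigma$ recursively. Its leading amplitude there equals that of the previous beam, up to sign. Finally, cut off the beam through $x_0$ at times slightly less than $-\varepsilon$.

The sum $Y$ satisfies (6.3). For small $\varepsilon$, only the last beam contributes to $\mathcal M(Y)$. If the integral of $f$ were nonzero, then (A) and (B) would contradict (6.4). This proves the claim.

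Thus $\mathcal Xf=0$ on $\sigma^mL_s$ for $m\ge1$. Adding the first segments of two opposite rays gives $\mathcal Xf=0$ on $L_s$ as well. By Lemma 3(i), $f=0$. $\square$

## 7. Proofs of Theorems 3 and 4

Here reflections are produced by the edge of $c_1$. Let a ray with phase $\varphi$ cross $\Sigma$ transversally, and let $\psi$ be the mirror phase. Let $n$ be the signed distance to $\partial\Omega$, with either choice of sign.

**Lemma 4.** *Let $q_\pm$ be smooth. Let $g\sim\sum_{j\ge0}\lambda^{-j}g_j$, where all $g_j$ are divisible by $n^p$ near the crossing point. Then there are beams $e^{i\lambda\varphi}b^+$ and $e^{i\lambda\psi}b^-$ whose Cauchy data on $\Sigma$ agree up to $O(\lambda^{-\infty})$ near that point, such that*
$$(\Box+q_+)(e^{i\lambda\varphi}b^+)\approx e^{i\lambda\varphi}g,\qquad(\Box+q_-)(e^{i\lambda\psi}b^-)\approx0 .$$
*Moreover, $b^+=\lambda^{-1}b_1^++\cdots$ and $b^-=\lambda^{-p-2}b^-_{p+2}+\cdots$. At the crossing point,*
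$$b_1^+=0,\qquad b^-_{p+2}=\frac{p!\,(g_0/n^p)}{(-2i\varphi_n)^{p+2}}. \tag{7.1}$$

*Proof.* All computations concern Taylor series at the crossing point. Set $b_0^\pm=0$. The Cauchy data agree if, on $\Sigma$,
$$b^+_{j+1}=b^-_{j+1}=\frac{\partial_nb_j^--\partial_nb_j^+}{2i\varphi_n}. \tag{7.2}$$
Together with (6.5), this determines all $b_j^\pm$ recursively.

The operator $\mathcal T$ equals $-2\varphi_n\partial_n$ plus terms without $\partial_n$. The operator $\Box$ equals $-\partial_n^2$ plus terms with at most one $\partial_n$. Induction on $j=1,\dots,p+1$ now gives $b_j^-=0$ and
$$b_j^+=\frac{g_0/n^p}{(-2i\varphi_n)^j}\ \partial_n^{\,j-1}\frac{n^{p+1}}{p+1}+O(n^{p+3-j}).$$
Indeed, for these $j$ the boundary values (7.2) vanish. For $j\ge2$, the terms of lowest order in $n$ in (6.5) give $-2i\varphi_n\partial_nb_j^+=\partial_n^2b_{j-1}^+$. Applying (7.2) once more yields (7.1). $\square$

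### 7.1. Proof of Theorem 3

We use the following observation. Suppose that a ray reaches a point $y$ at time $\tau(y)$ and is not the direct ray to $y$. Then $t<\tau(x)$ on this ray at all earlier times, and the gap $\tau(x)-t$ does not decrease backward in time. So, for small $\varepsilon$, a beam along it may be cut off shortly before $\tau(y)$ without affecting (6.3). All exterior beams are cut off in the region $t<-1$.

**Step 1. The function $f$ is flat on $\Gamma$.** Suppose that $f$ is divisible by $n^k$ near $\Gamma$, which is true for $k=0$. Let $y\in\Gamma$. Let $V=e^{i\lambda\varphi}a$ be a beam for $c_2$ along the mirror image of the direct ray at $(y,\tau(y))$, with $a_0\ne0$. This ray crosses $\Omega$ before the time $\tau(y)$.

Apply Lemma 4 with $p=k$, $g=fa$, $q_+=c_1$ and $q_-=0$, where $f$ and $c_1$ are extended smoothly from $\overline\Omega$. Let $Y=e^{i\lambda\varphi}b^+$ in $\Omega$, cut off as above, and let $Y=e^{i\lambda\psi}b^-$ outside $\Omega$. Then (6.3) holds, and the exterior beam follows the direct ray back to the source.

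By (6.4), (B) and (7.1), $f/n^k$ vanishes at $y$. Induction on $k$ proves the claim.

**Step 2. Integrals along reflected rays.** Let $\ell\in L_s$, and suppose that $y_m=y(\sigma^m\ell)\in\Gamma$. We claim that $\mathcal Xf(\sigma^m\ell)=0$.

Suppose not. Put $t_0=\tau(y_0)$ and $t_{j+1}=t_j+|y_{j+1}-y_j|$. Let $V=e^{i\lambda\varphi}a$ be a beam for $c_2$ along the chord from $(y_m,t_m)$ to $(y_{m+1},t_{m+1})$, with $a_0\neq0$. Again we build $Y$ backward in time.

At $(y_{m+1},t_{m+1})$, apply Lemma 4 with $p=0$, $g=fa$, $q_+=c_1$ and $q_-=0$. This gives an exterior beam and a beam on the chord. By (A), the leading amplitude of the second beam is nonzero at $y_m$. By Step 1, its source $1_\Omega fV$ is smooth near $y_m$ and vanishes outside $\Omega$.

Now take $j=m,m-1,\dots,0$ in turn. Suppose that we have a beam $e^{i\lambda\varphi}b$ on the chord starting at $(y_j,t_j)$, with a nonzero leading amplitude at $y_j$. Let $c^\sharp$ be a smooth extension of $c_1|_\Omega$. Continue the beam backward across $\Sigma$ as a solution for $c^\sharp$. Apply Lemma 4 with
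$$q_+=0,\qquad q_-=c^\sharp,\qquad g=c^\sharp b,$$
where the leading power of $\lambda$ is factored out and $p$ is as in (2.3). Near the crossing point set
$$Y=e^{i\lambda\varphi}(b+b^+)\ \text{ outside }\Omega,\qquad Y=e^{i\lambda\varphi}b+e^{i\lambda\psi}b^-\ \text{ in }\Omega .$$
The Cauchy data match, and the equation in (6.3) holds on both sides.

The new exterior beam has the same leading amplitude as $b$. The new interior beam runs along the preceding chord. Its order in $\lambda$ is lower by $p+2$, and its leading amplitude is nonzero by (2.3) and (7.1). For $j=0$ we cut off this interior beam, as explained above. The resulting function $Y$ satisfies (6.3).

The exterior beam at $y_0$ follows the direct ray back to the source. By (B), its contribution to $\mathcal M(Y)$ is comparable to a power of $\lambda$.

Every other exterior beam reaches some $y_j$, $j\ge1$, at time $t_j$. It can contribute only if it is the direct ray to $y_j$ and $t_j=\tau(y_j)$. For $j\ge2$ we have $t_j>\tau(y_j)$, since the path is broken. For $j=1$, the direct ray arrives from inside $\Omega$. So these beams contribute $O(\lambda^{-\infty})$. This contradicts (6.4) and proves the claim.

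**Step 3.** The set $O=\{\ell\in\mathcal B:y(\ell)\in\Gamma\}$ is open and contains $L_s$. By Step 2, $\mathcal Xf=0$ on $Z_s\cap O$. By Step 1 and Lemma 3(ii), $f=0$. $\square$

### 7.2. Proof of Theorem 4

By Rellich's lemma and unique continuation, the two scattered fields coincide outside $\Omega$ for the given frequencies $k$. The cutoff resolvents are meromorphic in $k$, so the fields also coincide there for $k=i\beta$ with large $\beta$.

On $\overline\Omega$, the free solution $(\beta^2-\Delta)^{-1}\mu$ is a constant multiple of $e^{-\beta\omega\cdot x}$. Hence $g_1-g_2$ is a constant multiple of the difference of the scattered fields at $k=i\beta$. It belongs to $H^2(\mathbb R^3)$ and vanishes outside $\Omega$. This gives (6.1), and the proof of Theorem 3 applies. $\square$
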